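\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\CC}{\mathbb{C}}\nc{\ZZ}{\mathbb{Z}}\nc{\OO}{\mathbb{O}}
\nc{\Fq}{\mathbb{F}_q}\nc{\Gm}{\mathbb{G}_m}
\nc{\cA}{\mathcal{A}}\nc{\cD}{\mathcal{D}}\nc{\cE}{\mathcal{E}}\nc{\cF}{\mathcal{F}}
\nc{\cG}{\mathcal{G}}\nc{\cL}{\mathcal{L}}\nc{\cM}{\mathcal{M}}\nc{\cN}{\mathcal{N}}
\nc{\cO}{\mathcal{O}}\nc{\cP}{\mathcal{P}}\nc{\cS}{\mathcal{S}}\nc{\cT}{\mathcal{T}}
\nc{\dG}{\check{G}}\nc{\dM}{\check{M}}\nc{\dP}{\check{P}}\nc{\dg}{\check{\mathfrak{g}}}
\nc{\ga}{\mathfrak{a}}\nc{\gl}{\mathfrak{l}}\nc{\gq}{\mathfrak{q}}
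\nc{\sw}{\mathsf{w}}\nc{\sT}{\mathsf{T}}\nc{\hT}{\widehat{\mathsf{T}}}\nc{\hO}{\widehat{\mathcal{O}}}
\nc{\git}{/\!\!/}\nc{\iso}{\,\widetilde\to\,}
\nc{\Bun}{\on{Bun}}\nc{\LS}{\on{LS}}\nc{\Nilp}{\mathrm{Nilp}}\nc{\IndCoh}{\on{IndCoh}}
\nc{\QCoh}{\on{QCoh}}\nc{\Rep}{\on{Rep}}\nc{\Vect}{\on{Vect}}\nc{\Eis}{\on{Eis}}
\nc{\Exc}{\on{Exc}}\nc{\Res}{\on{Res}}\nc{\Hall}{\on{Hall}}\nc{\Tr}{\on{Tr}}
\nc{\tr}{\on{tr}}\nc{\Lie}{\on{Lie}}\nc{\Sym}{\on{Sym}}\nc{\SL}{\on{SL}}
\nc{\Ad}{\on{Ad}}\nc{\ad}{\on{ad}}\nc{\Hom}{\on{Hom}}\nc{\Spec}{\on{Spec}}
\nc{\Crit}{\on{Crit}}\nc{\RG}{\on{R\Gamma}}\nc{\QED}{\hfill$\square$}

\begin{document}
\title[Geometric residues and Arthur's multiplicity formula]{Residues of geometric Eisenstein series and Arthur's multiplicity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $G$ be a split semisimple group over a global function field whose characteristic is not too small for $G$. We prove Arthur's multiplicity formula for everywhere unramified automorphic forms on $G$: the discrete spectrum, cuspidal and residual together, has a basis indexed by the elliptic Arthur parameters. For each such parameter we construct a residue functor on automorphic sheaves, whose trace of Frobenius is the corresponding form. The main point is that the geometric Langlands equivalence turns Langlands' criterion of square-integrability into the Hilbert--Mumford criterion of stability.
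\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\sssec{} The papers \cite{DL1, DL2} of Dhillon and Lysenko prepare the ground for a theory of residues of geometric Eisenstein series. Classically, residues serve to find the discrete spectrum, and Arthur's conjectures \cite{Ar} predict the answer. In this paper we prove this prediction for everywhere unramified forms over function fields, and we lift each discrete form to a residue functor on automorphic sheaves. Our route goes through the spectral side of the geometric Langlands equivalence. The semi-infinite IC-sheaves are not used.

\sssec{} Let $X_0$ be a smooth projective geometrically connected curve over $\Fq$, let $X$ be its base change to $\overline{\mathbb F}_q$, and $W_X$ its Weil group. Normalize $\deg: W_X\to\ZZ$ so that the geometric Frobenius $F_x$ at a closed point $x$ has degree $\deg x$, and set $\|w\|=q^{\deg w}$. Fix an identification $\overline{\mathbb Q}_\ell=\CC$. Let $G$ be a split connected reductive group with dual group $\dG$. The condition on the characteristic is given in Section~\ref{Sect_char}.

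A \emph{parameter} is an $\ell$-adically continuous homomorphism $\rho: W_X\to\dG$. It is \emph{semisimple} if the Zariski closure of its image is reductive. The excursion operators decompose the space of automorphic forms on $\Bun_G(\Fq)$ as $\oplus_\rho\, \cA(G)_\rho$, over the conjugacy classes of semisimple parameters (cf. Section~\ref{Sect_forms}). The Hecke operators act on $\cA(G)_\rho$ with the generalized eigenvalues given by $\rho$.

An \emph{Arthur parameter} is a homomorphism $\psi: W_X\times\SL_2\to\dG$, algebraic on $\SL_2$, whose restriction to $W_X$ is a semisimple parameter pure of weight zero. Write $S_\psi$ for its centralizer, and set
$$
\rho_\psi(w)=\psi\big(w,\on{diag}(\|w\|^{1/2},\|w\|^{-1/2})\big).
$$
For $G$ semisimple, $\psi$ is \emph{elliptic} if $S_\psi$ is finite. For $E\in\Rep(\dG)$ write $E=\oplus E_n$ for the grading by the torus of $\SL_2$.

\sssec{Main results} Our main result is the following.

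\begin{Thm}
\label{Th_main}
Let $G$ be semisimple. The space of square-integrable forms in $\cA(G)_\rho$ is one-dimensional if $\rho=\rho_\psi$ for an elliptic Arthur parameter $\psi$, and is zero otherwise. Generators $f_\psi$ of these lines, one for each conjugacy class of elliptic Arthur parameters, form a basis of the space of square-integrable automorphic forms on $\Bun_G(\Fq)$.
\end{Thm}

This is Arthur's multiplicity formula in the everywhere unramified case. Indeed, the unramified member of a packet pairs trivially with $S_\psi$. Arthur's sign character is trivial too, since it is built from unramified symplectic root numbers (cf. Lemma~\ref{Lm_root}).

Call a form \emph{weakly square-integrable} if it satisfies Langlands' criterion with non-strict inequalities (cf. Section~\ref{Sect_exponents}). We determine these forms as well.

\begin{Thm}
\label{Th_weak}
Let $G$ be reductive. The space of weakly square-integrable forms in $\cA(G)_\rho$ is zero unless $\rho=\rho_\psi$ for an Arthur parameter $\psi$. In that case it is the continuous dual of the completed local ring of $S_\psi\git S_\psi$ at $1$.
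\end{Thm}

The next result gives the geometric residues. We write $Shv_{\Nilp}(\Bun_G)$ for the category of sheaves with nilpotent singular support, and $\mathrm{H}_{E,x}$ for the Hecke functors.

\begin{Thm}
\label{Th_res}
Let $G$ be semisimple and $\psi$ elliptic. There is a continuous functor
$$
\Res_\psi: Shv_{\Nilp}(\Bun_G)\to\Vect,
$$
which preserves compactness, commutes with Frobenius, and has the following properties.

\smallskip\noindent
i) For $E\in\Rep(\dG)$ and $x\in X$ one has $\Res_\psi\circ \mathrm{H}_{E,x}\iso (\oplus_n E_n[-n])\otimes\Res_\psi$.

\smallskip\noindent
ii) After rescaling $f_\psi$ by a non-zero constant, for any compact Weil sheaf $\cF\in Shv_{\Nilp}(\Bun_G)$ one has
$$
\tr(\mathrm{Frob},\Res_\psi\cF)=\sum_{y\in\Bun_G(\Fq)}\frac{f_\psi(y)\tr(\mathrm{Frob},\cF_y)}{|\on{Aut}(y)|}.
$$

\smallskip\noindent
iii) If $\psi$ is non-trivial on $\SL_2$, then $\Res_\psi$ is non-zero on the geometric Eisenstein series from the parabolic dual to the Jacobson--Morozov parabolic of $\psi$.
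\end{Thm}

For $\cF$ an Eisenstein series, the right side of ii) is the pairing of a pseudo-Eisenstein series with a discrete form, which Langlands computes by iterated residues. Part iii) holds even if $f_\psi$ is cuspidal. So, at the level of sheaves, every non-tempered discrete form is a residue.

\sssec{Other results} We also get the following consequences.

\begin{Cor}
\label{Cor_main}
Let $G$ be semisimple.

\smallskip\noindent
i) Each $f_\psi$ is either cuspidal or orthogonal to all cusp forms. If $\psi$ is trivial on $\SL_2$, it is cuspidal. If $\psi$ is non-trivial on $\SL_2$ and $f_\psi$ is cuspidal, then $L(\frac12,\psi|_{W_X},\dg_{-1})=0$. In particular, no everywhere unramified cusp form has a non-zero even nilpotent orbit as its Arthur type.

\smallskip\noindent
ii) Every system of Hecke eigenvalues in the spectrum of $L^2(\Bun_G(\Fq))$ is that of $\rho_\psi$ for some Arthur parameter $\psi$.
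\end{Cor}

\sssec{The method} Near a semisimple parameter $\rho$, the spectral category is a category of matrix factorizations of a cubic function $\sw$ on a vector space $U$. We compute its trace of Frobenius equivariantly for the centralizer $L$ of $\rho$. The Frobenius weights of $\rho$ give a stability condition for the action of $L$ on $U$.

The key observation is that the destabilizing cocharacters are exactly those that give exponents forbidden by Langlands' criterion. By the window theorem, the weakly square-integrable forms are then dual to the trace on the semistable locus. A semistable critical point fixed by Frobenius turns out to be the same as an Arthur $\SL_2$, and it is stable when the parameter is elliptic.

\begin{Rem} For $\on{GL}_n$ the discrete spectrum is known by L.~Lafforgue \cite{LL} and M\oe glin--Waldspurger \cite{MW1}. For general $G$ the spherical spectrum coming from the trivial character of the torus was found in \cite{DHO} and \cite{KO}. The idea of replacing contour shifts by a stratification of a stack attached to $\dG$ is due to Kazhdan--Okounkov \cite{KO}. For irreducible $\rho$, multiplicity at most one is proved in (\cite{GR}, Section~1.5).

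The closest work is the program of Gaitsgory, V.~Lafforgue and Raskin. In \cite{R2} they announce the Ramanujan--Arthur conjecture for unramified cusp forms, and a link between the multiplicity formula and geometric Langlands. In \cite{GLR} they filter automorphic functions by coherent singular support. There the ellipticity of the Hecke-finite part of the graded pieces and the comparison with $L^2$ are conjectures, the former being described as work in progress. Corollary~\ref{Cor_main}~ii) should be compared with their Conjecture~3.1.7. We have not seen their forthcoming paper, which may overlap with Section~\ref{Sect_ss}.

The preprints \cite{O2, O3} attach a nilpotent orbit and an Arthur parameter to cusp forms of any level, without ellipticity or a multiplicity formula. We do not use them. The expectation that an Arthur parameter is a point of the space of coherent singular supports, with a sheared grading, comes from \cite{AG, BSV}.
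\end{Rem}

\ssec{Conventions}

\sssec{}
\label{Sect_char}
We impose on $\on{char}\Fq$, for $G$ and its Levi subgroups, the conditions of the restricted geometric Langlands theory (\cite{A1}, Sections~14.4.1 and D.1.1; \cite{O1}). They hold if the characteristic is large in terms of the root datum.

We rely on the results quoted in Theorem~\ref{Th_input}. One of them is the full support theorem of the preprint \cite{O1}. Section~\ref{Sect_support} shows that it is needed only to know that every Arthur parameter occurs.

\sssec{} Fix an invariant form $(\,,)$ on $\dg$, the sum of the Killing form and a rational positive definite form on the centre. Cocharacters, including rational and real ones, are viewed as elements of $\dg$. If a cocharacter $\lambda$ acts on a group or a vector space $Z$, write $Z^0$ for the fixed locus and $Z^+$ for the locus where $\lim_{t\to0}\lambda(t)z$ exists. Identity components are denoted $Z^\circ$. Reductive subgroups of $\dG$ may be disconnected.

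\sssec{} For categorical traces see \cite{GKRV, HSS}. A continuous functor which preserves compactness and commutes with Frobenius induces a map on traces of Frobenius. Traces take localization sequences to exact triangles and commute with filtered colimits. They are additive for semiorthogonal decompositions stable under Frobenius.

\section{Automorphic forms and the Langlands equivalence}

In this section we attach some linear algebra to a parameter, state the results we quote, and recall Langlands' criterion.

\ssec{Basic objects}

\sssec{} Fix a semisimple parameter $\rho$. Let $\sigma$ be its restriction to $\pi_1(X)$, and $H$ the Zariski closure of the image of $\sigma$. Set $A=Z_{\dG}(H)$ and $L=Z_{\dG}(\rho)$. The groups $H,A,L$ are reductive. Write $\ga=\Lie A$ and $\gl=\Lie L$.

By \cite{LL} and (\cite{De}, 1.3.4), an irreducible representation of $W_X$ is pure of some real weight. The weights grade the tensor category of representations of $\overline{\rho(W_X)}$, so they define a real cocharacter $\gamma$ of its centre. Thus $\gamma$ is a real cocharacter of $Z(L)$. For $E\in\Rep(\dG)$ the $n$-eigenspace $E_n$ of $\gamma$ is pure of weight $n$. If $\rho=\rho_\psi$, then $\gamma$ is given by the torus of $\SL_2$.

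\sssec{} Pick $w_0\in W_X$ of degree one. Let $F$ be the automorphism $\Ad\rho(w_0)$ of $A$. Its fixed group is $L$. It is semisimple, because $\overline{\rho(W_X)}/H$ is diagonalizable.

A point $aF$ of the coset $AF\subset A\rtimes F^{\ZZ}$ gives the extension $w_0\mapsto a\rho(w_0)$ of $\sigma$ to $W_X$. All extensions arise this way, and the semisimple ones correspond to the closed $A$-orbits. The group $A\rtimes F^\ZZ$ acts on $H^i(X,\dg_\sigma)$, with $aF$ acting as the geometric Frobenius of the corresponding Weil sheaf. The point $\phi=\gamma(q^{-1/2})F$ gives an extension pure of weight zero.

\sssec{} Set $V=H^1(X,\dg_\sigma)$, and let $\mu: V\to H^2(X,\dg_\sigma)$ be the map $v\mapsto\frac12[v,v]$. By Poincar\'e duality, $H^2(X,\dg_\sigma)^*=\ga(1)$, on which $F$ acts by $q^{-1}\Ad\rho(w_0)$. Set
$$
U=V\oplus\ga(1),\qquad \sw(v,x)=\langle x,\mu(v)\rangle .
$$
The function $\sw$ is invariant under $A\rtimes F^\ZZ$. By Poincar\'e duality on $V$,
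\begin{equation}
\label{eq_crit}
\Crit(\sw)=\{(v,x)\mid \mu(v)=0,\; x\cdot v=0\}.
\end{equation}

Write $U=U^\natural\oplus U^\flat$, where $U^\natural=V^\natural\oplus\gq$ is the generalized $1$-eigenspace of $F$, and $U^\flat$ is the sum of the other generalized eigenspaces. So,
$$
\gq=\{x\in\dg\mid \Ad\rho(w)x=\|w\|x\;\text{ for all } w\in W_X\}.
$$
By Deligne's theorem \cite{De}, $F$ has weight $n+1$ on $V_n=H^1(X,\dg_n)$. Hence
\begin{equation}
\label{eq_weights}
V^\natural\subset V_{-1},\qquad \gq\subset\ga_2 .
\end{equation}
Set $C=\Crit(\sw)\cap U^\natural$.

\ssec{The Langlands equivalence}

\sssec{} Write $\LS_{\dG}$ for the stack of local systems on $X$ with restricted variation \cite{A1}. Let $\Exc_G$ be the ring of functions on its Frobenius fixed locus, the \emph{excursion algebra}. It is finitely generated, and its maximal ideals are the conjugacy classes of semisimple parameters. Write $\cA_c(G)$ for the space of finitely supported functions on $\Bun_G(\Fq)$. We use the following known results, for $G$ and for its Levi subgroups.

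\begin{Thm}
\label{Th_input}
i) There is an equivalence
$$
Shv_{\Nilp}(\Bun_G)\iso\IndCoh_{\Nilp}(\LS_{\dG}),
$$
which commutes with Frobenius and with the action of $\QCoh(\LS_{\dG})$. In particular, $\mathrm{H}_{E,x}$ corresponds to tensoring by the tautological vector bundle attached to $(E,x)$.

\smallskip\noindent
ii) The trace of Frobenius on $Shv_{\Nilp}(\Bun_G)$ is $\cA_c(G)$, and the class of a compact Weil sheaf is its trace function. Under the resulting action of $\Exc_G$ on $\cA_c(G)$, the functions $\rho\mapsto\tr(\rho(F_x),E)$ act as the Hecke operators.

\smallskip\noindent
iii) Let $P$ be a parabolic with Levi quotient $M$. Consider the geometric Eisenstein functor of $*$-pullback and $!$-pushforward along $\Bun_M\gets\Bun_P\to\Bun_G$. After a normalizing shift and a central translation, it corresponds under i) to pullback and pushforward along $\LS_{\dM}\gets\LS_{\dP}\to\LS_{\dG}$. On traces of Frobenius this functor gives, up to a unit of $\Exc_M$, the unitarily normalized pseudo-Eisenstein map $\Eis_P:\cA_c(M)\to\cA_c(G)$.
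\end{Thm}

In \cite{GR} part i) is proved with $\LS_{\dG}$ replaced by a union $'\!\LS_{\dG}$ of its connected components, and $'\!\LS_{\dG}=\LS_{\dG}$ by \cite{O1}. Part ii) is \cite{A2} together with (\cite{GR}, Theorem~1.1.7 and Section~1.5); see also (\cite{GLR}, Section~0.1). The identification of functors in iii) is proved in \cite{GR}. It is canonical, so it commutes with Frobenius once the Tate twists are restored. The twist is the one for which $\Eis_P$ commutes with the Hecke operators. For the passage to functions see \cite{GV, R1}.

\sssec{}
\label{Sect_forms}
View a function on $\Bun_G(\Fq)$ as a functional on $\cA_c(G)$, using the weights $|\on{Aut}(y)|^{-1}$. Let $\cA(G)_\rho$ be the space of functions killed by a power of the maximal ideal of $\rho$.\footnote{Other conventions for the Hecke operators change this labelling by the Chevalley involution. This does not affect our statements.} These functions are finite under the Hecke algebra, that is, they are automorphic forms. Conversely, the functions killed by an ideal of finite codimension in the Hecke algebra form a finite-dimensional space (\cite{BJ}, Section~5), which is stable under $\Exc_G$. So the space of automorphic forms is $\oplus_\rho\,\cA(G)_\rho$.

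\ssec{Exponents}
\label{Sect_exponents}

\sssec{} Let $f$ be an automorphic form and $P$ a standard parabolic, possibly $G$ itself. The normalized constant term of $f$ is $f\circ\Eis_P$. The real parts $\nu$ of the generalized central characters occurring in it are the \emph{exponents} of $f$ along $P$. They are real cocharacters of $Z(\dM)$.

Say that $f$ is \emph{weakly square-integrable} if $(\nu,\lambda)\le0$ for every $P$, every exponent $\nu$ along $P$, and every cocharacter $\lambda$ with $(\dG^+,\dG^0)=(\dP,\dM)$. For $G$ semisimple, Langlands' criterion says that $f$ is square-integrable iff these inequalities are strict for all $P\ne G$. In (\cite{MW2}, I.4.11) it is stated for cuspidal exponents. This is equivalent, since the exponents along $P$ are the restrictions of the cuspidal exponents along the parabolics contained in $P$.

\sssec{}
\label{Sect_kappa}
A cocharacter $\lambda$ of $L$ defines $\dP=\dG^+$ and $\dM=\dG^0$, and $\rho$ factors through $\dM$. After a conjugation we get a standard parabolic $P$ and a parameter $\rho_\lambda$ for $M$. Every pair $(P,\rho_M)$ with $\rho_M$ semisimple and inducing $\rho$ arises this way, and there are finitely many such pairs.

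The map $\Eis_P$ is $\Exc_G$-linear (cf. Section~\ref{Sect_linear}). So for $f\in\cA(G)_\rho$ the constant term $f\circ\Eis_P$ lies in the sum of the corresponding spaces $\cA(M)_{\rho_M}$. Write $f_\lambda$ for its component in $\cA(M)_{\rho_\lambda}$. In particular, a form is (weakly) square-integrable iff its component in each $\cA(G)_\rho$ is.

Central translations are the Hecke operators attached to characters of $\dM$. So the exponent $\nu$ of a non-zero $f_\lambda$ satisfies
\begin{equation}
\label{eq_exponent}
(\nu,\lambda)=\tfrac{\kappa}{2}(\gamma,\lambda).
\end{equation}
Here $\kappa=\pm1$ depends only on the normalization of the Hecke action, and not on $\rho$ or $\lambda$. We will see in Section~\ref{Sect_sign} that $\kappa=-1$.

\section{A linear model of the spectral side}

In this section we describe the spectral category near $\sigma$, and the Eisenstein functors, in terms of $(U,\sw)$.

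\ssec{Formality}

\sssec{} Let $Y\subset V$ be the derived zero fibre of $\mu$, and $\widehat Y$ its formal completion along the null cone of the $A$-module $V$. For a cocharacter $\lambda$ of $L$ define similarly $Y^+\subset V^+$ and $Y^0\subset V^0$, using $\dg^+$ and $\dg^0$ in place of $\dg$. Let $\widehat Y^0$ be the completion of $Y^0$ along the null cone for $A^0$, and $\widehat Y^+$ its preimage in $Y^+$.

\begin{Pp}
\label{Pp_model}
There is a commutative diagram, compatible with Frobenius,
$$
\begin{array}{ccccc}
\widehat Y^0/A^0&\gets&\widehat Y^+/A^+&\to&\widehat Y/A\\
\downarrow&&\downarrow&&\downarrow\\
\LS_{\dM}&\gets&\LS_{\dP}&\to&\LS_{\dG}.
\end{array}
$$
The outer vertical arrows are isomorphisms onto the connected components of $\sigma$, and the left square is cartesian. The tautological vector bundles at $x\in X$ are pulled back from $BA$.
\end{Pp}

The proof is given in Appendix~\ref{Sect_formality}. It is an instance of the principle that purity implies formality (\cite{De}, Section~5.3; \cite{Pr}). Whether Frobenius acts on the top row by $F$ or by $F^{-1}$ is a matter of convention, and the arguments below apply to either.

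\ssec{Matrix factorizations}

\sssec{} Let an auxiliary $\Gm$ act on $U$, trivially on $V$ and with weight $2$ on $\ga(1)$. Let $K\subset A$ be an $F$-stable subgroup. All open subsets $\Omega\subset U$ below are stable under $K$, $F$ and $\Gm$. Write $\cM(\Omega/K)$ for the ind-completion of the category of coherent graded factorizations of $\sw$ on $\Omega/K$, as in (\cite{T2}, Section~2.1). Its objects are represented by $K\times\Gm$-equivariant sheaves with an endomorphism $d$ of degree one satisfying $d^2=\sw$.

For $K=A$ or $L$, and a cocharacter $\lambda$ of $L$, let
$$
\Hall^K_\lambda:\cM(U^0/K^0)\to\cM(U/K)
$$
be the pullback and pushforward along $U^0/K^0\gets U^+/K^+\to U/K$. It preserves compactness and commutes with $F$.

\sssec{}
\label{Sect_Koszul}
We use Koszul duality in the following form (\cite{T1}, Sections~2.3--2.4; \cite{AG}, Appendix~H). There is a $\Rep(A)$-linear equivalence $\IndCoh(Y/A)\iso\cM(U/A)$, which takes singular support to support. It takes the pullback and pushforward along $Y^0/A^0\gets Y^+/A^+\to Y/A$ to $\Hall^A_\lambda$, up to a shift and a twist by a character of $A^0$. These identifications are given by Koszul complexes natural in the linear data, so they commute with $F$.

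\section{Traces of Frobenius}

In this section we express $\cA(G)_\rho$ and the constant terms through $\cM(U/L)$, and then apply geometric invariant theory. Write $\sT(\Omega/K)$ for the total cohomology of $\Tr(F,\cM(\Omega/K))$. It is a module over $\cO(KF)^K$. Its grading plays no role.

\ssec{A formula for the trace}

\sssec{} For $(k,u)\in KF\times\Omega$ set
$$
a=ku-u\in U,\qquad b=\int_0^1 d\sw(u+ta)\,dt\in U^*.
$$
Then $\langle a,b\rangle=\sw(ku)-\sw(u)=0$. So $\cS=(\cO\otimes\wedge^\bullet U^*,\ \iota_a+b\wedge)$ is a factorization of zero on $KF\times\Omega$. Multiplication by each coordinate of $a$ and of $b$ is null-homotopic on $\cS$. Hence the cohomology of $\cS$ is supported on
\begin{equation}
\label{eq_support}
\{a=b=0\}=\{(k,u)\mid ku=u,\ d\sw(u)=0\}.
\end{equation}
This is an equality of schemes.

\begin{Lm}
\label{Lm_trace}
For $K$ reductive one has $\Tr(F,\cM(\Omega/K))\iso\RG(KF\times\Omega,\cS)^K$, compatibly with the restrictions to open subsets and to subgroups.
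\end{Lm}
\begin{proof}
By the theory of kernels for equivariant factorizations \cite{BFK1}, the category $\cM(\Omega/K)$ is dual to its analog for $-\sw$. The unit is $\delta_*\cO$ and the counit is $\RG\circ\delta^*$, where $\delta$ is the diagonal of $\Omega/K$. So the trace is obtained by restricting $\delta_*\cO$ to the graph of $F$ and taking global sections. Factor $\delta$ as
$$
\Omega/K\to(\Omega\times\Omega)/K\to\Omega/K\times\Omega/K .
$$
The direct image of $\cO$ under the first map is represented by the Koszul factorization. The latter is given by the formulas for $\cS$, with $(ku,u)$ replaced by $(u',u)$. The second map is smooth and affine, and its base change to the graph of $F$ is $(KF\times\Omega)/K$. The claim follows by base change.
\end{proof}

\begin{Pp}
\label{Pp_summand}
The factor of $\Exc_G$ attached to the component of $\sigma$ is $\cO(AF)^A$. The corresponding summand of $\cA_c(G)$ is $\sT(U/A)$.
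\end{Pp}
\begin{proof}
Let $k\in AF$ fix $(v,x)\in\Crit(\sw)$. The image of $v$ in $V\git A$ is fixed by $\phi$, and $\phi$ has weight one on $V$. So $v$ is in the null cone. Then $(k,v)$ is a Weil local system, and $x$ is a horizontal section of its adjoint bundle which Frobenius multiplies by $q$. So $x$ is nilpotent.

By Proposition~\ref{Pp_model} and Section~\ref{Sect_Koszul}, the summand of $\IndCoh_{\Nilp}(\LS_{\dG})$ attached to $\sigma$ is the kernel of a restriction $\cM(U/A)\to\cM(\Omega/A)$. We have just seen that (\ref{eq_support}) is empty over this $\Omega$. So $\sT(\Omega/A)=0$, and the second claim follows from Theorem~\ref{Th_input}.

For the first claim, compare \cite{GLRe}. The factor in question is the ring of $A$-invariant functions on the classical scheme $\{(k,v)\in AF\times Y\mid kv=v\}$. Such a function is invariant under $\phi$. Indeed, $\phi$ differs from $k$ by an element of $A$, and $k$ fixes $(k,v)$. On the other hand, $\phi$ has weight zero on $\cO(A)$, which is a quotient of $\cO(\dG)^H$. So it has weight $-n$ on functions of degree $n$ in $v$. Hence only degree zero occurs.
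\end{proof}

\ssec{Reduction to the centralizer}

\sssec{} Let $\hO$ be the completion of $\cO(AF)^A$ at the point $F$, that is, at $\rho$. The orbit of $F$ is closed with stabilizer $L$, and $LF$ is transversal to it. By Luna's slice theorem \cite{Lu}, $\hO$ is also the completion of $\cO(L)^L$ at $1$, and the map $LF/L\to AF/A$ becomes an isomorphism over $\hO$. Write $\hT$ for the extension of scalars of $\sT$ to $\hO$. By Lemma~\ref{Lm_trace}, the restriction gives
\begin{equation}
\label{eq_Luna}
\hT(U/A)\iso\hT(U/L).
\end{equation}
Define $\hO^0$ and $\hT(U^0/A^0)\iso\hT(U^0/L^0)$ in the same way, by completing $\cO(A^0F)^{A^0}$ at $F$.

\sssec{}
\label{Sect_local}
Let $L'\subset L^\circ$ be the set of $l$ such that $lF-1$ is invertible on $U^\flat$. It is the non-vanishing locus of an invariant function, which is a unit in $\hO$. Over $L'$ the set (\ref{eq_support}) lies in $L'F\times C$. So Lemma~\ref{Lm_trace} gives the following: \emph{if $\Omega_1\subset\Omega_2$ and $\Omega_1\cap C=\Omega_2\cap C$, then $\hT(\Omega_2/L)\iso\hT(\Omega_1/L)$.}

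\sssec{}
\label{Sect_linear}
Factor $\Hall_\lambda^K$ as
$$
\cM(U^0/K^0)\xrightarrow{J}\cM(U/K^+)\xrightarrow{\on{Ind}}\cM(U/K).
$$
The functor $J$ is $\Rep(K^0)$-linear and commutes with the restriction from $A$ to $L$. The functor $\on{Ind}$ is $\Rep(K)$-linear. Contracting by $\lambda$, we see that $\cO(K^+F)^{K^+}=\cO(K^0F)^{K^0}$. So the map induced by $\Hall^K_\lambda$ on traces is $\cO(KF)^K$-linear. This shows that $\Eis_P$ is $\Exc_G$-linear.

The map $\pi:K^+F/K^+\to KF/K$ is proper, so $\cO(K^0F)^{K^0}$ is finite over $\cO(KF)^K$. Hence $\hT(U^0/K^0)$ is a direct summand of $\sT(U^0/K^0)\otimes_{\cO(KF)^K}\hO$. For $K=L$ it is the whole module.

\begin{Pp}
\label{Pp_Mackey}
The isomorphism (\ref{eq_Luna}) identifies the image of $\hT(U^0/A^0)$ under $\Hall_\lambda^A$ with the image of $\hT(U^0/L^0)$ under $\Hall_\lambda^L$.
\end{Pp}
\begin{proof}
{\bf Step 1}. Let $\cD$ be a dualizable $\Rep(K)$-module category with a compatible Frobenius. Its pullback to $KF/K$ carries a $\QCoh(KF/K)$-linear automorphism. The trace of the latter is an object $\cT(\cD)\in\QCoh(KF/K)$, whose global sections are $\Tr(F,\cD)$. This construction is symmetric monoidal in $\cD$ and commutes with restriction of the group (\cite{GKRV}, Section~3; \cite{HSS}).

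One has $\cT(\Rep K^+)=\cP_K:=\pi_*\cO$, and the induction $\Rep K^+\to\Rep K$ gives a map $\tau_K:\cP_K\to\cO$. Since $K/K^+$ is smooth and proper, $\Rep K^+$ is self-dual over $\Rep K$, with unit and counit preserving compactness. The counit is the tensor product followed by the induction. Applying $\cT$, we see that $(p_1,p_2)\mapsto\tau_K(p_1p_2)$ is a perfect pairing on $\cP_K$.

We have $\cM(U/K^+)=\cM(U/K)\otimes_{\Rep K}\Rep K^+$. So on traces $\on{Ind}$ is given by $\on{id}\otimes\tau_K$.

\medskip\noindent
{\bf Step 2}. We claim that, over $\hO$, the map $L^+F/L^+\to A^+F/A^+$ is an isomorphism onto the open and closed substack lying over $\Spec\hO^0$. After the base change to $LF$ this map is
$$
\{(l,y)\in L\times L/L^+\mid ly=y\}\to\{(l,y)\in L\times A/A^+\mid lFy=y\}.
$$
It is a closed immersion. Over $\hO$ the operator $lF-1$ is invertible on $\ga/\gl$, hence on the normal space to $L/L^+$ at $y$. So the map is also \'etale, hence open.

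Suppose its image misses a part of the substack in question. This part is proper over $\hO\times_{\cO(AF)^A} AF/A$, so it has a point over the closed point $F$. This gives $aA^+\notin L/L^+$ such that $a^{-1}Fa\in A^+F$ has the same image as $F$ in $A^0F\git A^0$. Since $a^{-1}Fa$ is semisimple, it is $A^+$-conjugate to its limit in $A^0F$. This limit is semisimple too, so it is $A^0$-conjugate to $F$. Thus $a\in LA^+$, a contradiction.

\medskip\noindent
{\bf Step 3}. By Step 2, over $\hO$ the algebra $\cP_L$ is the direct factor of $\cP_A$ cut out by $\hO^0$. Both $\tau_L$ and the restriction of $\tau_A$ define perfect pairings on this factor. So they differ by a unit $c$ of $H^0(\cP_L)=\hO^0$. The map $J$ is $\hO^0$-linear and commutes with the restriction to $L$. Hence $\Hall^A_\lambda(t)=\Hall^L_\lambda(ct)$ for $t\in\hT(U^0/A^0)=\hT(U^0/L^0)$.
\end{proof}

From now on write $\Hall_\lambda$ for the map $\hT(U^0/L^0)\to\hT(U/L)$. Call a functional on an $\hO$-module \emph{continuous} if it is killed by a power of the maximal ideal. Combining Theorem~\ref{Th_input}, Section~\ref{Sect_Koszul} and Propositions~\ref{Pp_model}, \ref{Pp_summand}, \ref{Pp_Mackey}, we get the following.

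\begin{Cor}
\label{Cor_dictionary}
The space $\cA(G)_\rho$ is the continuous dual of $\hT(U/L)$. For $f\in\cA(G)_\rho$ one has $f_\lambda=0$ iff $f$ vanishes on the image of $\Hall_\lambda$. \QED
\end{Cor}

\ssec{The Kempf--Ness stratification}

\sssec{} Let $\theta$ be a rational cocharacter of $Z(L)$. The pairing with $\theta$ is a rational character of $L$. A point $u\in U$ is \emph{$\theta$-semistable} if $(\theta,\lambda)\ge0$ for every cocharacter $\lambda$ of $L$ with $u\in U^+$. Write $U^{ss}$ for the open set of such points.

Recall the Kempf--Ness stratification $U=S_1\sqcup\dots\sqcup S_N\sqcup U^{ss}$, cf. \cite{Ho}. Each $S_i$ is closed in the open set $\Omega_i=U-\cup_{j<i}S_j$. It comes with a cocharacter $\lambda_i$ satisfying $(\theta,\lambda_i)<0$, for which the following holds:
\begin{itemize}
\item $Z_i=U^0\cap\Omega_i$ is the semistable locus in $U^0$ for a rational character of $L^0$;
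\item $U^+\cap\Omega_i$ is the preimage of $Z_i$ in $U^+$, and $S_i=L\times^{L^+}(U^+\cap\Omega_i)$.
\end{itemize}

We use the window theorem of Halpern-Leistner \cite{HL} and Ballard--Favero--Katzarkov \cite{BFK2}, as stated in (\cite{T2}, Theorem~2.1). The category $\cM(Z_i/L^0)$ is the direct sum of its $\lambda_i$-weight parts. On the part of weight $j$, the pullback and pushforward through $S_i$ is fully faithful, with image $\cD_j\subset\cM(\Omega_i/L)$. There is a semiorthogonal decomposition of the compact objects
\begin{equation}
\label{eq_window}
\cM(\Omega_i/L)=\langle\dots,\cD_{-2},\cD_{-1},\mathcal W,\cD_0,\cD_1,\dots\rangle .
\end{equation}
Here $\mathcal W$ is defined by bounds on the $\lambda_i$-weights of the restriction to $Z_i$, and the restriction $\mathcal W\to\cM(\Omega_{i+1}/L)$ is an equivalence.

\begin{Pp}
\label{Pp_KN}
The restriction $\hT(U/L)\to\hT(U^{ss}/L)$ is surjective. Its kernel is the sum of the images of $\Hall_\lambda$ over all $\lambda$ with $(\theta,\lambda)<0$.
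\end{Pp}
\begin{proof}
Since $F$ commutes with $L$, it preserves the strata and each term of (\ref{eq_window}). By additivity, $\hT(\Omega_i/L)\to\hT(\Omega_{i+1}/L)$ is surjective, and its kernel is the image of $\hT(Z_i/L^0)$. This gives the surjectivity.

The same argument for $U^0$ shows that $\hT(U^0/L^0)\to\hT(Z_i/L^0)$ is surjective. By base change, the image of $\Hall_{\lambda_i}$ therefore surjects onto the kernel of $\hT(\Omega_i/L)\to\hT(\Omega_{i+1}/L)$. By descending induction on $i$, the kernel of the restriction to $U^{ss}$ lies in the sum of the images of the maps $\Hall_{\lambda_i}$.

Conversely, if $(\theta,\lambda)<0$ then $U^+$ does not meet $U^{ss}$. So the functor $\Hall^L_\lambda$ vanishes after the restriction to $U^{ss}$.
\end{proof}

\section{The semistable locus}
\label{Sect_ss}

In this section we take for $\theta$ the weight cocharacter $\gamma$ and compute $\hT(U^{ss}/L)$.

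\ssec{Semistable points and Arthur parameters}

\sssec{}
\label{Sect_theta}
If $\gamma$ is rational, set $\theta=\gamma$. Otherwise, consider the smallest rational affine subspace containing $\gamma$ in the space of real cocharacters of $Z(L)$. Pick in it a rational non-integral point $\theta$ close to $\gamma$. A character which is rational on $\gamma$ takes the same value on $\theta$. So, by (\ref{eq_weights}), $\theta$ acts by $-1$ on $V^\natural$ and by $2$ on $\gq$.

Pick a maximal torus of $\dG$ containing a maximal torus of $L$. Its Weyl fan has finitely many faces, each generated by finitely many rational vectors. Take $\theta$ so close to $\gamma$ that $(\theta,\cdot)$ and $(\gamma,\cdot)$ have the same signs on these vectors. Then they are non-negative on the same faces. If a cocharacter $\lambda$ of $L$ lies in an open face, this whole face lies in $Z(\dG^0)\subset L$, and $\Hall_\lambda$ depends only on the face. So the conditions $(\theta,\lambda)<0$ and $(\gamma,\lambda)<0$ single out the same collection of maps $\Hall_\lambda$.

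\begin{Lm}
\label{Lm_ss}
i) If $C\cap U^{ss}\ne\emptyset$, then $\rho=\rho_\psi$ for an Arthur parameter $\psi$.

\smallskip\noindent
ii) Let $\rho=\rho_\psi$, and let $e\in\gq$ be the image of the raising operator of $\mathfrak{sl}_2$. Then $\OO=L\cdot e\iso L/S_\psi$ is open in $\gq$, and $C\cap U^{ss}=\{0\}\times\OO$. The parameter $\rho$ determines $\psi$ up to conjugacy.

\smallskip\noindent
iii) Assume in addition $S_\psi$ finite. If $\lambda\ne0$ and $U^+$ meets $\{0\}\times\OO$, then $(\gamma,\lambda)>0$.
\end{Lm}
\begin{proof}
i) Let $(v,x)\in C\cap U^{ss}$. By the graded Jacobson--Morozov theorem, there is an $\mathfrak{sl}_2$-triple $(x,h,y)$ in $\ga$ with $h\in\gl$ and $\Ad\rho(w)y=\|w\|^{-1}y$. For $x=0$ take the zero triple. Consider the rational cocharacter $\lambda=h-\theta$ of $L$. (This cocharacter is familiar from Lusztig's work on graded Lie algebras.) It commutes with $x$, so $(h,\lambda)=([x,y],\lambda)=0$. Hence
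$$
(\theta,\lambda)=-(\lambda,\lambda).
$$
By (\ref{eq_crit}), $x\cdot v=0$. So the $h$-weights of $v$ are $\ge0$, and its $\lambda$-weights are $\ge1$. Thus $(v,x)\in U^+$, and the semistability forces $\lambda=0$. It follows that $v=0$ and that $\theta=h$ is integral, so $\theta=\gamma$. The parameter $w\mapsto\rho(w)\gamma(\|w\|^{-1/2})$ is pure of weight zero and commutes with the triple. Together they define $\psi$.

\medskip\noindent
ii) Now $\theta=\gamma$. The spaces $\gl$ and $\gq$ are the parts of degree $0$ and $2$ of the centralizer of $\psi(W_X)$ in $\dg$. So any $x\in\gq$ which lies in a triple with $h=\gamma$ satisfies $[\gl,x]=\gq$. Such an $x$ lies in the unique open $L$-orbit of $\gq$, which is $\OO$. This shows that $\rho$ determines $\psi$ and, by the proof of i), that $C\cap U^{ss}\subset\{0\}\times\OO$. The stabilizer of $e$ in $L$ fixes $e$ and $\gamma$, hence the whole triple. So it equals $S_\psi$.

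For the opposite inclusion, consider the polynomial on $\gq$
$$
\Delta(x)=\prod_{n>0}\det\big(\ad(x)^n:\dg_{-n}\to\dg_n\big)^n,
$$
computed in some bases. It does not vanish on $\OO$. Since $\sum_n n\tr(\lambda,\dg_n)=(\gamma,\lambda)$, one has
$$
\Delta(\lambda(t)x)=t^{(\gamma,\lambda)}\Delta(x)
$$
for every cocharacter $\lambda$ of $L$. So $\Delta(x)\ne0$ implies that $(0,x)$ is semistable. This proves ii), and shows that $\OO=\{\Delta\neq0\}$.

\medskip\noindent
iii) Let $x\in\OO$ have a limit $x_0$ under $\lambda$. If $(\gamma,\lambda)=0$, then $\Delta(x_0)=\Delta(x)\ne0$. So $\lambda$ fixes a point of $\OO$, which is impossible for $S_\psi$ finite.
\end{proof}

\ssec{Root numbers}

For the rest of Section~\ref{Sect_ss} assume $\rho=\rho_\psi$. Let $Q$ be the quadratic form $\sw(\cdot,e)$ on $V$. It is invariant under $F$ and $S_\psi$.

\begin{Lm}
\label{Lm_root}
The form $Q$ is non-degenerate on $V^\natural$, and $\dim V^\natural$ is even. The group $S_\psi$ acts trivially on $\det V^\natural$ and on $\det(V/(F-1)V)$.
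\end{Lm}
\begin{proof}
The form $(e,[\cdot,\cdot])$ on $\dg_{-1}$ is symplectic, and $\rho(w)$ multiplies it by $\|w\|^{-1}$. Let $E$ be either $\dg_{-1}$ or the $(-1)$-eigenspace in it of a semisimple element $s\in S_\psi$. Then $E$ is a Weil sheaf with a symplectic pairing $E\otimes E\to\CC(1)$. If $r$ is its rank, then $\det(F_x,E)=q_x^{-r/2}$ with $q_x=q^{\deg x}$.

By Poincar\'e duality, $Q$ is non-degenerate on $H^1(X,E)$, hence on the generalized $1$-eigenspace of $F$ in it. Let $m$ be the dimension of this eigenspace. Since $F$ is orthogonal, $\det(-F,H^1(X,E))=(-1)^m$. The spaces $H^0(X,E)$ and $H^2(X,E)$ are dual, so $\det(-F,\RG(X,E))^{-1}=(-1)^m$. On the other hand, let $g$ be the genus and $\omega$ a non-zero rational differential on $X_0$. The product formula (\cite{La}, Th\'eor\`eme~3.2.1.1) for an unramified sheaf reads
$$
\det(-F,\RG(X,E))^{-1}=q^{r(1-g)}\prod_x\big(q_x^{r}\det(F_x,E)\big)^{v_x(\omega)}.
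$$
It extends to Weil sheaves by twisting. The right side is $q^{r(1-g)}q^{(2g-2)r/2}=1$. So $m$ is even. Taking $E=\dg_{-1}$, we get the first two claims.

The eigenspaces of $s$ in $V^\natural$ for $\alpha$ and $\alpha^{-1}$ are dual $F$-modules. They have the same dimension and the same number of Jordan blocks. So only $\alpha=-1$ contributes to either determinant of $s$. This eigenspace has even dimension by the above. The number of its Jordan blocks is even too, because the blocks of even size of a unipotent orthogonal operator come in pairs. So both characters are trivial on semisimple elements, hence trivial.
\end{proof}

\ssec{The trace on the semistable locus}

\sssec{} Write $\hO_\psi$ for the completed local ring of $S_\psi\git S_\psi$ at $1$. It is the ring of invariant power series on $\Lie S_\psi$, so it is a domain. The map $S_\psi\git S_\psi\to L\git L$ is finite, and only $1$ maps to $1$. So $\hO_\psi=\cO(S_\psi)^{S_\psi}\otimes_{\cO(L)^L}\hO$.

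\begin{Pp}
\label{Pp_ss_trace}
There is an isomorphism of $\hO$-modules $\hT(U^{ss}/L)\iso\hO_\psi$.
\end{Pp}
\begin{proof}
Let $I\subset L'F\times U^{ss}$ be the scheme (\ref{eq_support}). The equation $lFu=u$ forces $u=(v,x)\in U^\natural$ scheme-theoretically. By Lemma~\ref{Lm_ss}, $x\in\OO$ at each point of $I$. For such $x$ the form $\sw(\cdot,x)$ is non-degenerate on $V^\natural$, so the equations $d\sw=0$ are equivalent to $v=0$. Thus
$$
I=\{(l,x)\in L'\times\OO\mid lx=x\}=L\times^{S_\psi}(S_\psi\cap L').
$$
This scheme is smooth of dimension $\dim L$, hence of codimension $\dim U$. By Lemma~\ref{Lm_spinor}, the cohomology of $\cS$ is a line bundle $\cL$ on $I$. Since $S_\psi\cap L'$ is affine and $S_\psi$ is reductive, Lemma~\ref{Lm_trace} gives
$$
\hT(U^{ss}/L)\iso\Gamma(S_\psi\cap L',\cL)^{S_\psi}\otimes_{\cO(L)^L}\hO .
$$

Consider the point $z=(F,(0,e))$. The image of the differential of $a$ at $z$ is $[\gl,e]+(F-1)U=\gq+(F-1)U$. Since $F$ is semisimple on $\ga(1)$, its cokernel is $V/(F-1)V$. By Lemma~\ref{Lm_spinor}, $\cL_z\iso\det(V/(F-1)V)^*$. By Lemma~\ref{Lm_root}, $S_\psi$ acts trivially on this line. So $\cL$ has an invariant section on $S_\psi\cap L'$ which is non-zero at $1$. Its zero locus is closed, invariant and disjoint from $\{1\}$, hence is separated from $1$ by an invariant function. So this section trivializes $\cL$ over $\hO_\psi$.
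\end{proof}

\section{Proofs of the main results}

\ssec{The discrete spectrum}

\begin{Lm}
\label{Lm_opposite}
Assume that $V^\natural=0$ and that $\gamma$ is rational and non-zero. Then for any $0\ne f\in\cA(G)_\rho$ there is $\lambda$ with $(\gamma,\lambda)>0$ and $f_\lambda\ne0$.
\end{Lm}
\begin{proof}
Use the opposite stability $\theta=-\gamma$. Every point of $C=\gq$ is destabilized by $\gamma$. By Section~\ref{Sect_local}, $\hT(U^{ss}/L)=0$. Now apply Proposition~\ref{Pp_KN} and Corollary~\ref{Cor_dictionary}.
\end{proof}

\sssec{}
\label{Sect_sign}
We can now fix the sign in (\ref{eq_exponent}). If $G$ is a torus, the sign is irrelevant. Otherwise, let $f\in\cA(G)_\rho$ be a non-zero component of the constant function. It is weakly square-integrable. Its Hecke eigenvalues show that $\gamma$ is conjugate to the sum of the positive coroots of $\dG$. So $\dg_{-1}=0$, and Lemma~\ref{Lm_opposite} applies. If $\kappa$ were $1$, then $f$ would have an exponent with $(\nu,\lambda)>0$. Hence $\kappa=-1$.

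\sssec{Proof of Theorem~\ref{Th_weak}} By (\ref{eq_exponent}), a form $f\in\cA(G)_\rho$ is weakly square-integrable iff $f_\lambda=0$ whenever $(\gamma,\lambda)<0$. Take $\theta$ as in Section~\ref{Sect_theta}. By Corollary~\ref{Cor_dictionary} and Proposition~\ref{Pp_KN}, such forms are the continuous functionals on $\hT(U^{ss}/L)$. If $\rho$ is not of the form $\rho_\psi$, this module vanishes by Lemma~\ref{Lm_ss}~i) and Section~\ref{Sect_local}. Otherwise it is $\hO_\psi$, by Proposition~\ref{Pp_ss_trace}. \QED

\sssec{Proof of Theorem~\ref{Th_main}} By Theorem~\ref{Th_weak} we may assume $\rho=\rho_\psi$.

\medskip\noindent
{\bf Step 1}. Let $\psi$ be elliptic. Then $\hO_\psi=\CC$, so the weakly square-integrable forms in $\cA(G)_\rho$ form a line $\CC f_\psi$. We must show that $(f_\psi)_\lambda=0$ if $\lambda\ne0$ and $(\gamma,\lambda)=0$.

The set $L\cdot U^+$ is closed, since $L/L^+$ is proper. Let $\Omega$ be its complement in $U^{ss}$. By Lemma~\ref{Lm_ss}~iii), $\Omega$ contains $C\cap U^{ss}$. By Section~\ref{Sect_local}, $f_\psi$ factors through $\hT(\Omega/L)$. The functor $\Hall^L_\lambda$ vanishes after the restriction to $\Omega$. So $(f_\psi)_\lambda=0$, and $f_\psi$ is square-integrable.

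\medskip\noindent
{\bf Step 2}. Let $\psi$ be non-elliptic. Suppose that $\cA(G)_\rho$ contains a square-integrable form $f\ne0$. We may assume that $f$ is a Hecke eigenfunction.

The Hecke operator attached to $(E,x)$ acts on $\hO_\psi$ as multiplication by $s\mapsto\tr(\rho(F_x)s^{\deg x},E)$. The group $S_\psi$ contains a non-trivial torus. As $s$ varies in this torus, the eigenvalues of $\rho(F_x)s^{\deg x}$ in a faithful representation vary. So there is a Hecke operator $D$ whose image in $\hO_\psi$ is a non-zero element of the maximal ideal.

Since $\hO_\psi$ is a complete local domain, $D$ is injective on it and surjective on its continuous dual. Thus $f=Df'$ for a weakly square-integrable form $f'$. Besides, $Df=0$. Since $D$ is a bounded normal operator on $L^2$, also $D^*f=0$.

Let $\delta_B$ be the modulus character of the Borel subgroup. By (\cite{MW2}, I.4.1), on a Siegel set $\delta_B^{-1/2}f'$ grows at most polynomially, while $\delta_B^{-1/2}f$ decays exponentially. So the double sum defining $\langle Df',f\rangle$ converges absolutely, and
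$$
\langle f,f\rangle=\langle Df',f\rangle=\langle f',D^*f\rangle=0 .
$$
This is a contradiction.

The last claim of the theorem follows from Section~\ref{Sect_kappa} and Lemma~\ref{Lm_ss}~ii). \QED

\sssec{Proof of Corollary~\ref{Cor_main}} i) The space $\cA_c(G)$ is the direct sum of the cusp forms and of the span of the images of $\Eis_P$ for $P\ne G$. The second summand is stable under $\Exc_G$. So is the first, since it is the space of Hecke-finite vectors \cite{VL}. Hence the projection to cusp forms preserves $\cA(G)_\rho$. It preserves square-integrability, so it acts on the line $\CC f_\psi$ by $0$ or $1$.

If $\psi$ is trivial on $\SL_2$, then $L=S_\psi$ is finite, so $f_\psi$ has no proper constant terms. Otherwise $\gamma\ne0$. The numerator of $L(\frac12,\psi|_{W_X},\dg_{-1})$ is $\det(1-F,V_{-1})$, and the denominator is non-zero by weights. If this $L$-value is non-zero, then $V^\natural=0$, and $f_\psi$ is not cuspidal by Lemma~\ref{Lm_opposite}.

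\medskip\noindent
ii) By the spectral decomposition (\cite{MW2}, Chapter~VI), such a system of eigenvalues is induced from a form on a Levi subgroup $M$, which has a unitary central character and is square-integrable modulo the centre. This form is weakly square-integrable. Apply Theorem~\ref{Th_weak} to $M$. \QED

\ssec{The residue functor}

\sssec{} Let $\psi$ be elliptic and $\rho=\rho_\psi$. By Lemma~\ref{Lm_root}, $F$ is a unipotent orthogonal operator on the even-dimensional space $V^\natural$. So it preserves a Lagrangian subspace $\Lambda\subset V^\natural$. Let $i:\Lambda\to U$ be the map $v\mapsto(v,e)$. Then $i^*\sw=0$.

Let $t\in\Gm$ act on $U$ by the auxiliary action composed with $\gamma(t)^{-1}$. This action fixes $e$ and has weight one on $\Lambda$. For $\cF\in\cM(U/A)$ the derived restriction $i^*\cF$ is then a graded factorization of zero, so its sections form a complex. Set
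$$
\Res_\psi(\cF)=\Gamma(\Lambda,i^*\cF).
$$
We view $\Res_\psi$ as a functor on $Shv_{\Nilp}(\Bun_G)$, by projecting to the component of $\sigma$. If $V^\natural=0$, it is just the fibre at $(0,e)$.

Put $F'=\gamma(-1)F$. Since $\gamma(-1)\in L$, the functors given by $F$ and $F'$ on $\cM(U/A)$ and $\cM(U/L)$ are canonically isomorphic. The operator $F'$ preserves $i(\Lambda)$. We use it to make $\Res_\psi$ commute with Frobenius.

\sssec{Proof of Theorem~\ref{Th_res}} {\bf Step 1}. If $\cF$ is coherent, the cohomology of $\Res_\psi(\cF)$ is a finitely generated $\cO(\Lambda)$-module supported on $i^{-1}(\Crit\sw)=\{0\}$. So $\Res_\psi$ preserves compactness.

For $E\in\Rep(A)$ the definition gives $\Res_\psi(\cF\otimes E)\iso\Res_\psi(\cF)\otimes(\oplus_nE_n[-n])$. With Proposition~\ref{Pp_model}, this proves i). If $E$ is $F$-equivariant, the supertrace of $F'$ on $\oplus_nE_n[-n]$ is $\tr(F,E)$. The characters of such $E$ span $\cO(AF)^A$. So the functional $f$ which $\Res_\psi$ induces on traces is killed by the maximal ideal of $\rho$. The same holds with $A$ replaced by $L$.

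\medskip\noindent
{\bf Step 2}. Let $\Omega\subset U^{ss}$ be the preimage of $\OO=\{\Delta\ne0\}$ under the projection $U\to\gq$. The functor $\Res_\psi$ factors through $\cM(\Omega/L)$, and $\hT(\Omega/L)=\hT(U^{ss}/L)$ by Section~\ref{Sect_local}. So $f$ is a multiple of $f_\psi$. By the surjectivity in Proposition~\ref{Pp_KN}, to prove ii) it suffices to find one class in $\sT(\Omega/L)$ on which $f$ is non-zero.

One has $(\Omega\cap U^\natural)/L=V^\natural/S_\psi$, with potential $Q$. Consider on it the $F'$-equivariant factorization $\oplus_{s\in S_\psi}\cO_{s\Lambda}$ with zero differential. Let $\cG$ be its direct image to $\Omega/L$. Since $\sw$ is $F$-invariant, it has no terms linear in $U^\flat$. So the Koszul resolution in the directions of $U^\flat$ gives
$$
f(\cG)=\det(1-F,(U^\flat)^*)\sum_{s\in S_\psi}\tr\big(F',\Gamma(\Lambda,\cO_{s\Lambda}|_\Lambda)\big),
$$
where the restrictions are derived. The determinant is non-zero.

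Represent $\cO_{s\Lambda}$ by the Koszul factorization $\cO\otimes\wedge^\bullet(V^\natural/s\Lambda)^*$ of $Q$. Its generators all have degree zero, because linear functions on $V^\natural$ have degree one. By Lemma~\ref{Lm_spinor}, its restriction to $\Lambda$ has one-dimensional cohomology, spanned by a spinor of the parity of $\dim(\Lambda\cap s\Lambda)$. On this line the unipotent operator $F$ acts trivially, and $\gamma(-1)$ acts by the parity. By Lemma~\ref{Lm_root}, $s$ has determinant one on $V^\natural$, so $\dim(\Lambda\cap s\Lambda)\equiv\dim\Lambda \pmod 2$. Hence the sum is $(-1)^{\dim\Lambda}|S_\psi|\ne0$. This proves ii).

\medskip\noindent
{\bf Step 3}. Take $\lambda=\gamma$. Let $U^{>0}\subset U$ be the sum of the positive weight spaces; it contains $(0,e)$. For $\tau\in\Rep(A^0)$, the skyscraper at $0\in U^0$ with fibre $\tau$ comes from $Shv_{\Nilp}(\Bun_M)$. By base change, $\Res_\psi\circ\Hall^A_\lambda$ sends it to
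$$
\RG(\Lambda\times A/A^+,\cN\otimes\tau).
$$
Here $\cN$ is the pullback of $\cO_{U^{>0}}$ under $\Lambda\times A/A^+\to U/A^+$.

Suppose that all these complexes vanish. Then the same holds for all $\tau\in\Rep(A^+)$. Since $\Lambda\times A/A^+\to BA^+$ is affine, we get $\cN=0$. But the fibre of $\cN$ at the base point is the fibre of the Koszul factorization of $\cO_{U^{>0}}$ at $(0,e)$. Its differential is zero there, because $(0,e)$ lies in $U^{>0}$ and is critical for $\sw$. So $\cN\ne0$. This proves iii). \QED

\ssec{The role of the full support theorem}
\label{Sect_support}

\begin{Pp}
Without \cite{O1}, our results hold with Arthur parameters restricted to those whose restriction to $\pi_1(X)$ lies in $'\!\LS_{\dG}$. In particular, the ellipticity of discrete parameters and the bound of one on multiplicities do not depend on \cite{O1}.
\end{Pp}
\begin{proof}
If $\sigma\notin{}'\!\LS_{\dG}$, then $\cA(G)_\rho=0$. Let $\sigma\in{}'\!\LS_{\dG}$. All we need is that $\sigma\in{}'\!\LS_{\dM}$ whenever $\rho$ factors through a Levi subgroup $\dM$.

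The spectral Eisenstein functor is non-zero on the component of $\sigma$, by Step~3 above applied at the origin of $U$. So, by Theorem~\ref{Th_input}~iii), the property passes from a Levi subgroup to a larger one. We may thus assume that $\dM$ is the centralizer of a maximal torus $S$ of $L$. Twisting by $\gamma$, we may assume $\rho$ pure of weight zero.

For $t$ in the maximal compact subgroup of $S$ let $\rho_t(w)=\rho(w)t^{\deg w}$. This is an Arthur parameter trivial on $\SL_2$. Propositions~\ref{Pp_KN} and \ref{Pp_ss_trace} concern only the spectral side, and they give $\cA(G)_{\rho_t}\ne0$. Taking a minimal non-zero constant term, we see that $\rho_t$ is induced from the parameter $\rho'_t$ of a cuspidal form on some Levi subgroup $M_t$.

The cuspidal quotient of $\cA_c(M_t)$ is finitely generated under central translations. So the cuspidal parameters of $M_t$ lie in a variety of dimension $\dim Z(\dM_t)$. The classes of the $\rho_t$ have Zariski closure of dimension $\dim S$. Hence $\dim Z(\dM_t)\ge\dim S$ for some $t$. Since $S$ is a maximal torus in the centralizer of $\rho_t$, the pair $(\dM_t,\rho'_t)$ is then conjugate to $(\dM,\rho_t)$. Finally, $'\!\LS_{\dM}$ is the support of $Shv_{\Nilp}(\Bun_M)$, so it is respected by the resulting isomorphism $M_t\iso M$. Thus $\sigma\in{}'\!\LS_{\dM}$.
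\end{proof}

\appendix

\section{Generalities}

\ssec{Spinor complexes}

\begin{Lm}
\label{Lm_spinor}
Let $Z$ be a smooth variety, $U$ a vector space, and $(a,b):Z\to U\oplus U^*$ a map with $\langle a,b\rangle=0$. Assume that its zero scheme $I$ is smooth of codimension $\dim U$. Then the cohomology of $(\cO_Z\otimes\wedge^\bullet U^*,\ \iota_a+b\wedge)$ is a line bundle $\cL$ on $I$. For $z\in I$ one has canonically $\cL_z\iso\det(\on{Coker}da_z)^*$, and $\cL_z$ has the parity of $\dim\on{Coker}da_z$.
\end{Lm}
\begin{proof}
The differential of $(a,b)$ embeds the normal bundle $N$ of $I$ into $\cO_I\otimes(U\oplus U^*)$. The image is isotropic of rank $\dim U$, so it is Lagrangian. Hence the spinor bundle $\cO_I\otimes\wedge^\bullet U^*$ is locally free of rank one over $\wedge^\bullet N$. Let $\cL$ be its line subbundle annihilated by $N$.

Filter our complex by the powers of the ideal of $I$. The differential raises the order by one. Its leading part is locally the Koszul differential on $\Sym(N^*)\otimes\wedge^\bullet N$, whose cohomology is $\cL$, placed in order zero. Successive approximation on the completion along $I$ now shows two things: every local section of $\cL$ lifts to a cocycle, and every cocycle vanishing on $I$ is a coboundary. The cohomology is coherent and supported on $I$, so it is $\cL$.

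Finally, the pure spinor of $N_z$ is the product of a generator of $\det(N_z\cap U^*)$ with the exponential of a $2$-form, and $N_z\cap U^*$ is the annihilator of the image of $da_z$. Taking the term of lowest degree gives the last claim.
\end{proof}

\ssec{Proof of Proposition~\ref{Pp_model}}
\label{Sect_formality}

\sssec{} The tensor functor $\sigma^*:\Rep(H)\to Shv(X)$ preserves compactness. Let $R$ be the value of its right adjoint on the constant sheaf. This is a commutative algebra in $\Rep(H)$, and $\sigma^*$ extends to a fully faithful tensor functor on $H$-equivariant $R$-modules. All this commutes with Frobenius, which acts on $H$ by $\Ad\rho(w_0)$.

The finite-dimensional Frobenius-equivariant representations of $H$ are the Weil sheaves whose geometric monodromy factors through $H$. If two of them, $E$ and $E'$, are pure of different weights, then Frobenius has no eigenvalue $1$ on $\Hom_H(E,E')$. So there are no derived maps between them in the equivariant category.

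One has $\Hom_H(E,H^iR)=H^i(X,E^*)$. By \cite{LL, De}, $H^iR$ is therefore a union of representations pure of weight $i$. By the previous paragraph, the complexes with this property form an ordinary tensor category, on which the cohomology functor is fully faithful. So $R\iso H^\bullet R$ as Frobenius-equivariant commutative algebras. We may thus assume that $R=\CC\oplus R^1[-1]\oplus R^2[-2]$, with zero differential.

\sssec{} Let $\Gamma$ be one of $\dG,\dP,\dM$, and $\widehat Y_\Gamma/A_\Gamma$ the corresponding term of the top row. Then $Y_\Gamma$ is the derived Maurer--Cartan scheme of the graded Lie algebra $(R^{>0}\otimes\Lie\Gamma)^H$. Let $B$ be an eventually coconnective algebra of finite type, and $\xi$ a $B$-point of $\widehat Y_\Gamma$. Set
$$
\cE_\xi(E)=(B\otimes R\otimes E,\ d_B+\xi),\qquad E\in\Rep(\Gamma).
$$
This is a lax tensor functor to $H$-equivariant $B\otimes R$-modules. Its formation commutes with derived base change in $B$, since $\cE_\xi(E)$ has a finite filtration by free $B$-modules.

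We claim that it is a tensor functor, and that the natural map $\cE_\xi(E)\otimes_R\CC\to B\otimes E$ is an isomorphism. Both claims can be checked at the geometric points of $\Spec B$. There, by the Hilbert--Mumford criterion, $\xi$ has positive weights for some cocharacter of $A_\Gamma$. This cocharacter filters $\cE_\xi(E)$ by finitely many free $R$-modules, for which the claims are clear.

Since $H^0R=\CC$, all augmentations of $R$ are homotopic. So the fibre of $\cE_\xi(E)$ at $x\in X$ is $B\otimes E$, and $\cE_\xi$ is a $B$-point of $\LS_\Gamma$. The construction is equivariant for $A_\Gamma\rtimes F^\ZZ$ and functorial in $\Gamma$. This gives the diagram of the proposition and its last claim. Write $c_\Gamma$ for the vertical arrows. They are formally \'etale, since on both sides the tangent complex at $\xi$ is $\cE_\xi(\Lie\Gamma)^H[1]$.

\sssec{} Let $\Gamma$ be reductive. Rigidify the local systems at $x$. By (\cite{A1}, Theorem~1.4.5 and Section~3.7), the component of $\sigma$ then becomes a formal affine $\Gamma$-scheme with a single closed orbit $\Gamma/A_\Gamma$. So is $\Gamma\times^{A_\Gamma}\widehat Y_\Gamma$. Being formally \'etale, $c_\Gamma$ identifies their completions along this orbit.

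Both classical ind-schemes are unions of affine $\Gamma$-schemes $Z$ of finite type with a single closed orbit. The ring $\cO(Z)^\Gamma$ is Artinian, so the isotypic components of $\cO(Z)$ are finite-dimensional. Hence $\cO(Z)$ is the algebra of $\Gamma$-finite vectors in its completion along the closed orbit. So an equivariant map from the completion of $Z$ to an affine $\Gamma$-scheme extends uniquely to $Z$.

Apply this to the target $\Gamma\times^{A_\Gamma}Y_\Gamma$. The extension lands set-theoretically in the null cone, because $Z$ has a single closed orbit. We get a map in the direction opposite to $c_\Gamma$, which is inverse to it by the uniqueness. So $c_\Gamma$ is an isomorphism onto the component of $\sigma$ at the classical level. Since it is formally \'etale, it is an isomorphism.

\sssec{} Finally, filter the unipotent radical of $\dP$ by the $\lambda$-weights. This presents $\LS_{\dP}$ and $\widehat Y^+/A^+$ as finite towers over the component of $\LS_{\dM}$, and the construction of $c_{\dP}$ is compatible with the towers. At the $n$-th step, in both towers, a lift of a point $\xi$ is a trivialization of an obstruction class in the complex $\cE_\xi(\dg^{\lambda=n})^H[2]$. The map $c_{\dP}$ identifies these complexes and these classes. By induction on $n$, the left square is cartesian. \QED

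\begin{thebibliography}{GKRV}
\bibitem[A1]{A1} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum, Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.
\bibitem[A2]{A2} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum, Y.~Varshavsky, \emph{Automorphic functions as the trace of Frobenius}, arXiv:2102.07906.
\bibitem[AG]{AG} D.~Arinkin, D.~Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).
\bibitem[Ar]{Ar} J.~Arthur, \emph{Unipotent automorphic representations: conjectures}, Ast\'erisque 171--172 (1989), 13--71.
\bibitem[BFK1]{BFK1} M.~Ballard, D.~Favero, L.~Katzarkov, \emph{A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ. Math. IH\'ES 120 (2014).
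\bibitem[BFK2]{BFK2} M.~Ballard, D.~Favero, L.~Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746 (2019).
\bibitem[BJ]{BJ} A.~Borel, H.~Jacquet, \emph{Automorphic forms and automorphic representations}, Proc. Sympos. Pure Math. 33, Part 1 (1979).
\bibitem[BSV]{BSV} D.~Ben-Zvi, Y.~Sakellaridis, A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[DHO]{DHO} M.~De Martino, V.~Heiermann, E.~Opdam, \emph{On the unramified spherical automorphic spectrum}, arXiv:1512.08566.
\bibitem[DL1]{DL1} G.~Dhillon, S.~Lysenko, \emph{Semi-infinite parabolic IC-sheaf}, arXiv:2310.06386.
\bibitem[DL2]{DL2} G.~Dhillon, S.~Lysenko, \emph{Semi-infinite parabolic IC-sheaf II: the Ran space version}, arXiv preprint (2025).
\bibitem[GKRV]{GKRV} D.~Gaitsgory, D.~Kazhdan, N.~Rozenblyum, Y.~Varshavsky, \emph{A toy model for the Drinfeld--Lafforgue shtuka construction}, Indag. Math. 33 (2022).
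\bibitem[GLR]{GLR} D.~Gaitsgory, V.~Lafforgue, S.~Raskin, \emph{Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.
\bibitem[GLRe]{GLRe} D.~Gaitsgory, K.~Lin, W.~Reeves, \emph{On the excursion algebra}, preprint.
\bibitem[GR]{GR} D.~Gaitsgory, S.~Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.
\bibitem[GV]{GV} D.~Gaitsgory, Y.~Varshavsky, \emph{Local terms for the categorical trace}, arXiv preprint.
\bibitem[HL]{HL} D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Ho]{Ho} V.~Hoskins, \emph{Stratifications associated to reductive group actions on affine spaces}, Q. J. Math. 65 (2014).
\bibitem[HSS]{HSS} M.~Hoyois, S.~Scherotzke, N.~Sibilla, \emph{Higher traces, noncommutative motives, and the categorified Chern character}, Adv. Math. 309 (2017).
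\bibitem[KO]{KO} D.~Kazhdan, A.~Okounkov, \emph{On the unramified Eisenstein spectrum}, arXiv:2203.03486.
\bibitem[La]{La} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).
\bibitem[LL]{LL} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[Lu]{Lu} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem[MW1]{MW1} C.~M\oe glin, J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\on{GL}(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[MW2]{MW2} C.~M\oe glin, J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113 (1995).
\bibitem[O1]{O1} OpenAI, \emph{The restricted geometric Langlands equivalence in positive characteristic}, preprint (2026), github.com/openai/math.
\bibitem[O2]{O2} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint (2026), github.com/openai/math.
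\bibitem[O3]{O3} OpenAI, \emph{Global Arthur enhancements of cuspidal excursion parameters}, preprint (2026), github.com/openai/math.
\bibitem[Pr]{Pr} J.~Pridham, \emph{Weight decompositions on \'etale fundamental groups}, Amer. J. Math. 131 (2009).
\bibitem[R1]{R1} S.~Raskin, \emph{An arithmetic application of geometric Langlands}, preprint.
\bibitem[R2]{R2} S.~Raskin, \emph{Conjectures of Arthur and Ramanujan for unramified automorphic forms: announcement}, contribution to the Proceedings of the ICM 2026.
\bibitem[T1]{T1} Y.~Toda, \emph{Categorical Donaldson--Thomas theory for local surfaces}, Lecture Notes in Math. 2350 (2024).
\bibitem[T2]{T2} Y.~Toda, \emph{Semiorthogonal decompositions for categorical Donaldson--Thomas theory via $\Theta$-stratifications}, arXiv:2106.05496.
\bibitem[VL]{VL} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
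\end{thebibliography}

\end{document}
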